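\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\title{Perturbing surface groups into lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every homomorphism from a surface group to a totally disconnected locally compact group
can be virtually perturbed into any given uniform lattice.
In $\SU(2,1)$ the corresponding statement is false.
This settles a question of Bowen.
\end{abstract}

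\maketitle

It is usually much easier to construct a subgroup of a locally compact group $G$ than a subgroup of a
given uniform lattice $\Lambda \subset G$.
For free groups, a theorem of Bowen \cite[Th.~1.1]{Bowen} reduces the second task to the first:
any homomorphism from a finitely generated free group to $G$ has arbitrarily small perturbations
which, on a finite-index subgroup, are homomorphisms into $\Lambda$.
Right after stating it, Bowen raises the question of whether the same is true for surface groups.
His proof finds a periodic point in any subshift of finite type that carries an invariant measure,
and he points out that this step fails for surface groups.

The motivation was the surface subgroup conjecture for uniform lattices in $\PSL_2(\C)$.
That conjecture, and the closely related Ehrenpreis conjecture, were later proved by
Kahn and Markovi\'c \cite{KM1,KM2}.
Their construction of surface subgroups was extended to other Lie groups by Hamenst\"adt \cite{Ham} and by
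Kahn, Labourie and Mozes \cite{KLM}; see \cite{Kassel} for a survey.
These works use exponential mixing, and produce surfaces modelled on Fuchsian representations.
For totally disconnected groups there are results on particular families,
such as the lattices of Bourdon's buildings \cite{FT}.

We give two answers to Bowen's question.
Theorem~\ref{th:td} shows that the answer is positive for \emph{every totally disconnected} group $G$,
with no hypothesis on the uniform lattice or on the homomorphism.
This covers all algebraic groups over non-archimedean local fields and all automorphism groups of
connected locally finite complexes, and it can be viewed as a non-archimedean Ehrenpreis theorem.
Theorem~\ref{th:conn} shows that the answer is negative in general, already for a convex cocompact
surface group in $\SU(2,1)$.

The first theorem has a consequence for Gromov's surface subgroup problem:
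if one uniform lattice in the automorphism group of a locally finite hyperbolic graph
contains a quasiconvex surface subgroup, then all of them do (Corollary~\ref{cor:hyp}).
Its proof is a cut-and-paste construction which uses no mixing.
It combines Willis's tidy subgroups \cite{Willis}, rational weights as in \cite{Bowen},
and a gluing in the style of Leighton's theorem \cite{Leighton} and of Woodhouse's version of it for
graphs with fins \cite{Woodhouse}.
The second theorem rests on Toledo's rigidity theorem \cite{Toledo}.

Definitions and tools are collected in Section~\ref{sec:background}.
The positive result is proved in Section~\ref{sec:td} and the negative one in Section~\ref{sec:conn}.

\section{Background}\label{sec:background}

\subsection{}\label{ss:pert}
Throughout, $\Sigma$ is a closed connected oriented surface of genus at least $2$, and
$\Delta = \pi_1(\Sigma)$; such a group is a \emph{surface group}.
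Covers are not assumed to be connected.
Let $G$ be a locally compact group, and let $\Lambda \subset G$ be a \emph{uniform lattice}, that is,
a discrete cocompact subgroup.

Let $\rho\colon \Delta \to G$ be a homomorphism, $S \subset \Delta$ a finite set and $U$ a
neighbourhood of $1$ in $G$.
An \emph{$(S,U)$-perturbation} of $\rho$ is a map $\varphi\colon \Delta \to G$ such that
\[
  \varphi(\gamma s) \in \varphi(\gamma)\rho(s)U \qquad (\gamma \in \Delta,\ s \in S).
\]
It is \emph{virtually a homomorphism into $\Lambda$} if there is a finite-index subgroup
$\Delta' \subset \Delta$ with $\varphi(\Delta') \subset \Lambda$ and
\[
  \varphi(\gamma\delta) = \varphi(\gamma)\varphi(\delta) \qquad (\gamma \in \Delta',\ \delta \in \Delta).
\]
These are the definitions of \cite{Bowen}, where $S$ is a symmetric generating set and $U$ is the
$\epsilon$-ball of a left-invariant metric.
We say that $\rho$ \emph{can be virtually perturbed into $\Lambda$} if such a map $\varphi$ exists
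for all $S$ and $U$.
By continuity of multiplication, it is equivalent to ask this for one symmetric generating set $S$
and all $U$.

\subsection{}\label{ss:td}
Suppose that $G$ is totally disconnected.
By van Dantzig's theorem, its compact open subgroups form a basis of neighbourhoods of $1$.
If such a subgroup $K$ is small enough, then $\Lambda$ acts freely on $G/K$.
Indeed, write $G = \Lambda Q$ with $Q$ compact, and take $K$ so small that
$\bigcup_{g \in Q} gKg^{-1}$ meets $\Lambda$ only in $1$.

Given $c \in G$ and a compact open subgroup $L$, a \emph{$(c,L)$-chain} of length $n$ is a sequence
$(x_0L, \dots, x_nL)$ in $G/L$ with $x_j^{-1}x_{j+1} \in LcL$ for all $j$.
The next lemma is a form of the first step of Willis's tidying procedure \cite{Willis}.

\begin{lemma}\label{lem:tidy}
Let $c \in G$. Every neighbourhood of $1$ contains a compact open subgroup $L$ such that,
for every $n \geq 0$, the group $G$ is transitive on the $(c,L)$-chains of length $n$.
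\end{lemma}

\begin{proof}
Among the compact open subgroups in the given neighbourhood, choose $L$ minimizing
\[
  d(L) = |LcL/L| = [L : L \cap cLc^{-1}].
\]
The stabilizer of the chain $(c^{-n}L, \dots, c^{-1}L, L)$ is $L_n = \bigcap_{j=0}^n c^{-j}Lc^j$.
Since $L_n \cap cL_nc^{-1} = L_n \cap cLc^{-1}$, the $L_n$-orbit of $cL$ has $d(L_n) \geq d(L)$ elements.
It is therefore all of $LcL/L$.
So the stabilizer of this chain is transitive on its extensions by one step, and the lemma follows by
induction on $n$.
\end{proof}

\subsection{}\label{ss:squares}
We make $\Sigma$ into a square complex.
Choose a pants decomposition, and in each pair of pants choose a spine which is a theta graph:
two vertices joined by three edges.
Let $\Theta$ be the disjoint union of these spines.
Each edge of $\Theta$ has two \emph{sides}.
Each vertex $v$ has three \emph{corners} $(v; e, e')$, one for each unordered pair of distinct edges
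of $\Theta$ at $v$.

Cutting $\Sigma$ along $\Theta$ leaves finitely many annuli.
Their boundary circles form a graph $\partial\Theta$, whose vertices are the corners of $\Theta$ and
whose edges are the sides.
Each circle has length two.
We divide each annulus into two squares by adding two edges across it, called \emph{rungs}.

A finite cover $\Theta' \to \Theta$ is the spine of a finite cover of the union of the pants.
It has sides, corners and a boundary graph $\partial\Theta'$ in the same way, and $\partial\Theta'$ covers
$\partial\Theta$.
We will adjust the degrees of boundary circles by the following standard device
(compare Wise's omnipotence theorem \cite{Wise}).

\begin{lemma}\label{lem:degrees}
Let $\Theta' \to \Theta$ be a finite cover, and assign a positive integer $\delta(\sigma)$ to each circle
$\sigma$ of $\partial\Theta'$.
There are an integer $t \geq 1$ and a finite cover $\Theta'' \to \Theta'$ of constant positive degree such that
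every circle of $\partial\Theta''$ above $\sigma$ covers $\sigma$ with degree $t/\delta(\sigma)$.
\end{lemma}

\begin{proof}
Let $t$ be a common multiple of the numbers $4\delta(\sigma)$.
In the surface with spine $\Theta'$, cap each boundary circle $\sigma$ with a disc containing a cone point of
order $t/\delta(\sigma) \geq 4$.
A component covering a pair of pants with degree $q$ has at most $3q$ boundary circles, so it becomes an
orbifold of Euler characteristic at most $-q + 3q/4 < 0$.
This orbifold is hyperbolic, hence finitely covered by a surface.
After taking disjoint copies, these covers have the same degree for all components.
Now remove the preimages of the discs.
\end{proof}

\subsection{}\label{ss:toledo}
Let $G = \SU(2,1)$.
The kernel of the universal covering $\widetilde G \to G$ is central, and we identify it with $\Z$.
A homomorphism $\rho\colon \Delta \to G$ has a characteristic number $\tau(\rho) \in \Z$, computed as follows.
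Take any cell decomposition of $\Sigma$ and any $G$-valued $1$-cocycle with holonomy $\rho$.
Lift its values to $\widetilde G$, giving inverse lifts to opposite edges.
The product around each positively oriented $2$-cell lies in the kernel $\Z$, and $\tau(\rho)$ is the sum of
these integers.
Up to a fixed non-zero factor, $\tau$ is the Toledo invariant.

We use Toledo's theorem \cite{Toledo}, together with Goldman's \cite{Goldman}, in the following form.
There is a constant $\tau_0 > 0$ such that
\[
  |\tau(\rho)| \leq \tau_0\, |\chi(\Sigma)|
\]
for all $\Sigma$ and $\rho$, with equality if and only if $\rho$ preserves a complex geodesic of the complex
hyperbolic plane and $\Delta$ acts on it faithfully as a cocompact Fuchsian group.
In that case $\rho$ is called \emph{maximal}.
In particular, a maximal homomorphism is injective and preserves a line in $\C^3$.

\section{The totally disconnected case}\label{sec:td}

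Our main result is the following.

\begin{theorem}\label{th:td}
Let $G$ be a totally disconnected locally compact group and $\Lambda \subset G$ a uniform lattice.
Every homomorphism $\rho$ from a surface group to $G$ can be virtually perturbed into $\Lambda$.
\end{theorem}

\begin{proof}
Fix $S$ and $U$, and give $\Sigma$ the square structure of \S\ref{ss:squares}.
We first translate the problem into one about a finite complex $Y$ lying over $\Sigma$.
We then solve it assuming that $Y$ contains suitable annuli, which are constructed last.

\medskip
\noindent\emph{Step 1: the complex $Y$.}
Let $v_0$ be a base vertex and $\tilde v_0$ a lift to the universal cover $\widetilde\Sigma$.
Choose a $\rho$-equivariant map $F$ from the vertices of $\widetilde\Sigma$ to $G$ with $F(\tilde v_0) = 1$.
For an oriented edge $e$ of $\Sigma$, with a lift going from $\tilde v$ to $\tilde w$, put
\[
  a_e = F(\tilde v)^{-1}F(\tilde w).
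\]
This is independent of the lift, and defines a $1$-cocycle with holonomy $\rho$.
Represent each $s \in S$ by an edge loop $e_1 \cdots e_r$ at $v_0$, so that
$a_{e_1} \cdots a_{e_r} = \rho(s)$.
Choose a compact open subgroup $V$ such that, for each of these loops,
\begin{equation}\label{eq:V}
  V a_{e_1} V a_{e_2} V \cdots V a_{e_r} V \subset \rho(s)U.
\end{equation}
Let $K \subset V$ be an open subgroup such that $\Lambda$ acts freely on $G/K$.
One more smallness condition will be imposed on $K$ in Step~3.

Define a square complex $\widetilde Y$ with a cellular map to $\Sigma$ as follows.
The vertices above $v$ are the pairs $(v, gK)$ with $gK \in G/K$.
Above an edge $e$ from $v$ to $w$, there is an edge from $(v,gK)$ to $(w,hK)$ exactly when
\[
  g^{-1}h \in
  \begin{cases}
    K a_e K & \text{if $e$ is an edge of $\Theta$,}\\
    V a_e V & \text{if $e$ is a rung.}
  \end{cases}
\]
Finally, attach a square along every closed lift of the boundary path of a square of $\Sigma$.
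The complex $\widetilde Y$ is locally finite, $G$ acts on it on the left, and $\Lambda$ acts freely.
Hence $Y = \Lambda \backslash \widetilde Y$ is a finite square complex over $\Sigma$, and
$\widetilde Y \to Y$ is a principal $\Lambda$-bundle.

It suffices to find a finite cover $\Sigma' \to \Sigma$ which lifts to a cellular map $\Sigma' \to Y$
that is onto on vertices.
To see this, choose a base vertex of $\Sigma'$ mapping to the class of $(v_0,K)$, and let
$\Delta' \subset \Delta$ be the fundamental group of its component.
The map $\widetilde\Sigma \to \Sigma' \to Y$ lifts to a map $\widetilde\Sigma \to \widetilde Y$ sending
$\tilde v_0$ to $(v_0,K)$, and this lift is equivariant for a homomorphism $\rho'\colon \Delta' \to \Lambda$.
Choosing one coset representative for each $\Delta'$-orbit of vertices, we get a $\rho'$-equivariant map $F'$
from the vertices of $\widetilde\Sigma$ to $G$, with $F'(\tilde v_0) = 1$ and
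$F'(\tilde v)^{-1}F'(\tilde w) \in Va_eV$ along every lift of every edge $e$.
Put $\varphi(\gamma) = F'(\gamma\tilde v_0)$.
By \eqref{eq:V}, this is an $(S,U)$-perturbation of $\rho$.
It agrees with $\rho'$ on $\Delta'$, and by equivariance it is virtually a homomorphism into $\Lambda$.

Let $Z \subset Y$ and $\widetilde Z \subset \widetilde Y$ be the graphs lying above $\Theta$, and let
$N = |\Lambda \backslash G/K|$.
If $e$ is an edge of $\Theta$ starting at $v$, then each of the $N$ vertices of $Z$ above $v$ meets exactly
\[
  d_e = |Ka_eK/K|
\]
edges above $e$.
Counting these edges from both ends shows that $d_e$ does not depend on the orientation of $e$.
A \emph{corner} of $Z$, or of $\widetilde Z$, is a vertex together with two edges at it that lie above
distinct edges of $\Theta$.
There are $Nd_ed_{e'}$ corners of $Z$ above the corner $(v;e,e')$.

Let $A$ be one of the annuli obtained by cutting $\Sigma$ along $\Theta$.
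Suppose that $B \to A$ is a finite cover, and that $B \to A \to \Sigma$ is lifted to $Y$.
Then each vertex of $\partial B$, with its two boundary edges, is mapped to a corner of $Z$.

\begin{claim}
If $K$ is small enough, then each annulus $A$ has a non-empty finite cover $B_A$, with a lift to $Y$,
such that the following holds.
For every corner $\kappa$ of $\Theta$ on $\partial A$, all corners of $Z$ above $\kappa$ are the image of the
same number of vertices of $\partial B_A$.
\end{claim}

\noindent\emph{Step 2: building $\Sigma'$ from the Claim.}
After taking disjoint copies, all the covers $B_A \to A$ have the same degree $m$.
Let $B$ be their disjoint union and let $C = \partial B$, a cover of $\partial\Theta$ of degree $m$.
Every corner of $Z$ above $(v;e,e')$ is the image of exactly
\begin{equation}\label{eq:mult}
  \frac{m}{N d_e d_{e'}}
\end{equation}
vertices of $C$.

Consider one component of $\Theta$, with vertices $v, w$ and edges $e_1, e_2, e_3$, and write $d_i = d_{e_i}$.
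A \emph{tripod} at $v$ is a triple $(b_{12}, b_{13}, b_{23})$ of vertices of $C$ whose images are corners of
the form
\[
  (x;\varepsilon_1,\varepsilon_2), \qquad (x;\varepsilon_1,\varepsilon_3), \qquad
  (x;\varepsilon_2,\varepsilon_3),
\]
where $x$ is a vertex of $Z$ above $v$ and $\varepsilon_i$ is an edge at $x$ above $e_i$.
Tripods at $w$ are defined likewise.
A \emph{band} over $e_i$ is a pair of edges of $C$, one above each side of $e_i$, with the same image in $Z$.
A tripod determines one band over each $e_i$.
For instance, its band over $e_1$ consists of the edges of $C$ at $b_{12}$ and $b_{13}$ that map to
$\varepsilon_1$.

Conversely, fix a band over $e_1$.
Its endpoints above $v$ determine $b_{12}$ and $b_{13}$, and hence
$x, \varepsilon_1, \varepsilon_2, \varepsilon_3$.
By \eqref{eq:mult} there are $m/(Nd_2d_3)$ choices for $b_{23}$.
So the band belongs to $m/(Nd_2d_3)$ tripods at $v$, and by the same count to equally many tripods at $w$.
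Match these two sets of tripods bijectively, and join matched tripods by an edge lying over $e_1$.
Do this for every band, over every edge of every component of $\Theta$.

The result is a finite graph $\Theta'$ whose vertices are the tripods.
It covers $\Theta$, because each tripod meets exactly one edge over each $e_i$.
Sending a tripod to its vertex $x$, and an edge to the image of its band, lifts this covering to $Z$.
The lift is onto on vertices, since the numbers \eqref{eq:mult} are positive.

There is also a map of graphs $\partial\Theta' \to C$.
It sends the corner of a tripod between the edges over $e_i$ and $e_j$ to $b_{ij}$, and it sends the two sides
of an edge to the two members of its band.
It commutes with the maps to $Z$ and with the coverings of $\partial\Theta$.
The number of tripods containing a given vertex $b_{12}$ is found by choosing $\varepsilon_3$, then $b_{13}$,
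then $b_{23}$.
It equals
\[
  d_3 \cdot \frac{m}{Nd_1d_3} \cdot \frac{m}{Nd_2d_3} = \frac{m^2}{N^2d_1d_2d_3},
\]
which is symmetric in the three indices.
Thus $\partial\Theta' \to C$ is a covering whose degree is positive and depends only on the component of
$\Theta$.
Replacing the part of $\Theta'$ above each component by a suitable number of copies, we may assume that this
degree is a constant $k$.

Apply Lemma~\ref{lem:degrees}, taking for $\delta(\sigma)$ the degree of $\sigma$ over its image in $C$.
We get a cover $\Theta'' \to \Theta'$, of degree $l$ say, in which every circle of $\partial\Theta''$ has degree
$t$ over its image in $C$.
Each circle of $C$ is then covered by exactly $kl/t$ circles of $\partial\Theta''$.
Let $B''$ consist of $kl/t$ copies of the connected $t$-fold cover of each component of $B$.
Then $\partial B''$ and $\partial\Theta''$ are isomorphic as covers of $C$.
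Attach $B''$ to $\Theta''$ by such an isomorphism.
Every side and every corner of $\Theta''$ is used exactly once, so the resulting complex $\Sigma'$ is a
finite cover of $\Sigma$.
The maps $B'' \to B \to Y$ and $\Theta'' \to \Theta' \to Z$ agree along $\partial B''$.
Together they give the lift $\Sigma' \to Y$ required in Step~1.

\medskip
\noindent\emph{Step 3: proof of the Claim.}
Fix an annulus $A$.
Its universal cover is a strip of squares, with vertices $u_i$ on the left boundary, vertices $w_i$ on the
right boundary, and rungs $u_iw_i$ $(i \in \Z)$.
The deck group is generated by $i \mapsto i+2$.
Let $p_i$ and $q_i$ be the products of the $a_e$ along paths in the strip from $u_0$ to $u_i$ and to $w_i$
respectively.
With $c = p_2$, we have
\[
  p_{i+2} = cp_i, \qquad q_{i+2} = cq_i.
\]
Choose $L$ as in Lemma~\ref{lem:tidy} for this $c$, and then $K$, so small that
\begin{equation}\label{eq:small}
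  p_r^{-1}Lp_r \subset V, \qquad p_rKp_r^{-1} \subset L, \qquad q_rKq_r^{-1} \subset L
  \qquad (r = 0,1).
\end{equation}
There are finitely many annuli, so one $K$ works for all of them.

Let $n \geq 1$.
A \emph{left path} is a lift to $\widetilde Z$ of the path $u_0 \cdots u_{2n+1}$.
In other words, it is a sequence $(g_iK)_{0 \leq i \leq 2n+1}$ with
$g_i^{-1}g_{i+1} \in Kp_i^{-1}p_{i+1}K$.
For $i = 2j+r$ with $r \in \{0,1\}$, put $y_i = g_ip_r^{-1}$.
By \eqref{eq:small}, the coset $y_iL$ depends only on $g_iK$, and
\begin{align*}
  y_{2j}^{-1}\,y_{2j+1} &\in (p_0Kp_0^{-1})(p_1Kp_1^{-1}) \subset L,\\
  y_{2j+1}^{-1}\,y_{2j+2} &\in (p_1Kp_1^{-1})\,c\,(p_0Kp_0^{-1}) \subset LcL.
\end{align*}
So the cosets $y_{2j}L = y_{2j+1}L$, for $0 \leq j \leq n$, form a $(c,L)$-chain.
We call it the \emph{shadow} of the left path.
\emph{Right paths} $(h_iK)$ and their shadows are defined in the same way, using $w_i$ and $q_i$.
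Their shadows are again $(c,L)$-chains of length $n$.

Let $\Omega_n$ be the set of pairs formed by a left path and a right path with the same shadow.
For such a pair and $i = 2j+r$, we have
\[
  g_i^{-1}h_i \in p_r^{-1}Lq_r \subset V p_r^{-1}q_r = V p_i^{-1}q_i .
\]
Hence the two paths are joined by a rung of $\widetilde Y$ at every index $i$.
They therefore bound a lift to $\widetilde Y$ of the part of the strip between the rungs $0$ and $2n+1$.

The two shadow maps are $G$-equivariant and have finite fibres.
By the choice of $L$ their common target is a single $G$-orbit, so each of them is onto, with fibres of constant
size.
It follows that the projection from $\Omega_n$ to the left paths is onto with fibres of constant size.
For $1 \leq i \leq 2n$, the same is true of the map sending a left path to its corner at $u_i$, since the
number of ways to extend a corner to a path is a fixed product of numbers $d_e$.
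As $\Lambda$ acts freely on the corners of $\widetilde Z$, the fibre sizes are unchanged on passing to quotients
by $\Lambda$.
The same reasoning applies on the right.
We conclude:
\begin{itemize}
\item[$(*)$] for a uniformly random element of the finite set $\Lambda \backslash \Omega_n$ and for
$1 \leq i \leq 2n$, the corner at $u_i$ is uniformly distributed among the corners of $Z$ above the
corresponding corner of $\Theta$, and so is the corner at $w_i$.
\end{itemize}

To close up these strips, consider the following finite directed graph.
Its nodes are the squares of $Y$ above the two squares of $A$.
There is an arc from one node to another when the last rung of the former is the first rung of the latter, in
the direction of increasing $i$.
Each arc \emph{carries} two corners of $Z$, one at each end of the common rung.
An element of $\Lambda \backslash \Omega_n$ determines a directed walk with $2n$ arcs.
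Let $\omega_n(\alpha)$ be $1/n$ times the expected number of passages of this walk through the arc $\alpha$.

At each node, the incoming and outgoing $\omega_n$-weights differ by at most $1/n$.
Let $\kappa$ be one of the four corners of $\Theta$ on $\partial A$, and let $\nu_\kappa$ be the number of
corners of $Z$ above it.
Exactly $n$ of the vertices $u_i, w_i$ with $1 \leq i \leq 2n$ lie above $\kappa$.
So by $(*)$, the arcs carrying any given corner above $\kappa$ have total weight $1/\nu_\kappa$.
A subsequential limit of the $\omega_n$ is therefore a non-negative weight $\omega$ such that:
\begin{enumerate}
\item[(a)] at each node, the incoming and outgoing weights are equal;
\item[(b)] for each $\kappa$, the arcs carrying a given corner above $\kappa$ have total weight $1/\nu_\kappa$.
\end{enumerate}
These are finitely many linear equations with rational coefficients, so they also have a non-negative rational
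solution.
Clear its denominators.
By (a), the resulting integer weight is a sum of closed directed walks, and each closed walk is a finite cover
of $A$ with a lift to $Y$.
By (b), their disjoint union $B_A$ satisfies the Claim.
This completes the proof.
\end{proof}

We record two geometric consequences.
In both, $\Aut(X)$ has the topology of pointwise convergence on vertices, which makes it a totally disconnected
locally compact group.

\begin{corollary}\label{cor:hyp}
Let $X$ be a connected, locally finite, Gromov hyperbolic graph.
Suppose that some surface group acts on $X$ by automorphisms, with quasi-isometrically embedded orbits.
Then every uniform lattice in $\Aut(X)$ contains a quasiconvex surface subgroup.
\end{corollary}

\begin{proof}
Let $\rho\colon \Delta \to \Aut(X)$ be the action and $o$ a vertex.
Apply Theorem~\ref{th:td}, with $U$ the stabilizer of $o$ and $S$ the ball of radius $R$ for a word metric on
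$\Delta$.
The resulting map $\varphi$ satisfies
\[
  d(\varphi(\gamma)o, \varphi(\gamma s)o) = d(o,\rho(s)o) \qquad (\gamma \in \Delta,\ s \in S).
\]
So $\gamma \mapsto \varphi(\gamma)o$ sends geodesics to $R$-local quasi-geodesics, with constants independent of
$R$.
For $R$ large, the local-to-global principle in hyperbolic spaces \cite[Ch.~3]{CDP} shows that these are
uniform quasi-geodesics.
The homomorphism $\varphi|_{\Delta'}$ is thus a quasi-isometric embedding into the lattice.
It is injective because $\Delta'$ is torsion-free.
\end{proof}

\begin{corollary}\label{cor:leighton}
Two finite connected simplicial complexes with isomorphic universal covers have a common finite cover, provided
that the fundamental group of one of them is a surface group.
\end{corollary}

\begin{proof}
Let $X$ be the universal cover, and let $\Delta, \Lambda \subset \Aut(X)$ be the two deck groups.
Choose a finite subcomplex $Q$ such that every closed vertex star lies in a $\Delta$-translate of $Q$.
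Apply Theorem~\ref{th:td} to the inclusion of $\Delta$, with $S = \{s \in \Delta \mid sQ \cap Q \neq \emptyset\}$
and with $U$ the pointwise stabilizer of $Q$.
Define $\Phi(\gamma x) = \varphi(\gamma)x$ for $\gamma \in \Delta$ and $x \in Q$.
This is well defined: if $x = sy$ with $y \in Q$, then
$\varphi(\gamma s)y = \varphi(\gamma)sy = \varphi(\gamma)x$.
On every closed star $\Phi$ agrees with an automorphism of $X$.
So $\Phi\colon X \to X$ is a covering, and hence an automorphism.
Finally $\Phi\gamma\Phi^{-1} = \varphi(\gamma) \in \Lambda$ for $\gamma \in \Delta'$, so $\Delta' \backslash X$
covers both complexes.
\end{proof}

\begin{remark}
Theorem~\ref{th:td} passes to any group containing a surface group $\Delta$ with finite index, such as a
cocompact Fuchsian group.
One extends a perturbation of $\rho|_\Delta$ by $\varphi(\gamma r) = \varphi(\gamma)\rho(r)$, where $r$ runs
through a set of right coset representatives containing $1$.

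On the other hand, it is false for products of two free groups.
Otherwise the proof of Corollary~\ref{cor:leighton} would make the simple lattices of Burger and Mozes \cite{BM}
commensurable with such a product.
\end{remark}

\section{The connected case}\label{sec:conn}

Without total disconnectedness, a characteristic class can obstruct the perturbation.

\begin{theorem}\label{th:conn}
There is a uniform lattice $\Lambda \subset \SU(2,1)$ such that every surface group has a faithful convex
cocompact representation in $\SU(2,1)$ which cannot be virtually perturbed into $\Lambda$.
\end{theorem}

\begin{proof}
Let $G = \SU(2,1)$, and let $\rho\colon \Delta \to \SU(1,1) \subset G$ be a lift of the holonomy of a hyperbolic
metric on $\Sigma$.
It is faithful, convex cocompact and maximal.
Let $\Lambda$ be an arithmetic lattice of the second type, such as those used in \cite{PY}.
Thus $\Lambda$ is uniform and is contained in $D^\times$, where $D$ is a central division algebra of degree $3$
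over a CM field $E \subset \C$, embedded in $D \otimes_E \C = \mathrm{M}_3(\C)$.

No maximal homomorphism takes values in $\Lambda$.
This is well known (compare \cite{MT}), and the argument is short.
The $E$-span of a non-abelian subgroup of $D^\times$ is a non-commutative division subalgebra of $D$.
Its dimension over $E$ divides $9$, and division algebras of dimension $1$ or $3$ are commutative, so it equals
$D$.
The subgroup therefore spans $\mathrm{M}_3(\C)$ over $\C$ and preserves no line.
By \S\ref{ss:toledo}, it is not the image of a maximal homomorphism.

It remains to show that small perturbations of $\rho$ are again maximal on $\Delta'$.
Let $S = \{a_1, b_1, \dots, a_g, b_g\}$ be standard generators of $\Delta$, and give $\Sigma$ the corresponding
cell structure, with one $2$-cell attached along $W = \prod_i [a_i,b_i]$.
Choose a lift $\tilde\rho(s) \in \widetilde G$ of $\rho(s)$ for each $s \in S$.
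The value of $W$ on these lifts is the element $\tau(\rho)$ of the discrete subgroup $\Z \subset \widetilde G$.
Hence there is a neighbourhood $\widetilde U$ of $1$ in $\widetilde G$ with the following property.
Suppose that each letter $s^{\pm1}$ of $W$ is replaced by $(\tilde\rho(s)u)^{\pm1}$, where
$u \in \widetilde U$ may depend on the position of the letter.
If the resulting product lies in $\Z$, then it equals $\tau(\rho)$.
Let $U$ be the image of $\widetilde U$ in $G$.

Assume that $\varphi$ is an $(S,U)$-perturbation of $\rho$ which is virtually a homomorphism into $\Lambda$.
Let $\Delta'$ be as in \S\ref{ss:pert}, let $d$ be its index, and let $\Sigma' \to \Sigma$ be the corresponding
cover.
The edges of $\Sigma'$ are the pairs $(\Delta'\gamma, s)$, and
\[
  (\Delta'\gamma, s) \longmapsto \varphi(\gamma)^{-1}\varphi(\gamma s) \in \rho(s)U
\]
is a well-defined $1$-cocycle on $\Sigma'$ with holonomy $\varphi|_{\Delta'}$.
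Lift each of its values to $\tilde\rho(s)\widetilde U$.
By the choice of $\widetilde U$, each of the $d$ two-cells of $\Sigma'$ contributes $\tau(\rho)$ to the
characteristic number.
Therefore
\[
  |\tau(\varphi|_{\Delta'})| = d\,|\tau(\rho)| = \tau_0\,|\chi(\Sigma')|.
\]
So $\varphi|_{\Delta'}$ is a maximal homomorphism with values in $\Lambda$, a contradiction.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{th:td} breaks down at Step~3.
There, errors made along the two boundaries of an annulus are absorbed by the subgroup $L$ and never accumulate.
A Lie group has no small subgroups, and the two boundaries can drift apart along the centralizer of $c$.
We do not attempt here to determine which homomorphisms into a given Lie group can be virtually perturbed into
a given lattice.
\end{remark}

\end{document}
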